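\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\GSp{\mathrm{GSp}}\def\Sp{\mathrm{Sp}}
\def\PGSp{\mathrm{PGSp}}\def\Pa{\mathrm{Pa}}\def\Kl{\mathrm{Kl}}\def\Frob{\mathrm{Frob}}
\def\Gal{\mathrm{Gal}}\def\can{\mathrm{can}}\def\var{\mathrm{var}}
\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\FF{\mathbb{F}}\def\TT{\mathbb{T}}
\def\VV{\mathbb{V}}\def\PP{\mathbb{P}}\def\bA{\mathbb{A}}
\def\cO{\mathcal{O}}\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cL{\mathcal{L}}\def\cT{\mathcal{T}}\def\cX{\mathcal{X}}
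\def\cD{\mathcal{D}}\def\cB{\mathcal{B}}\def\cN{\mathcal{N}}
\def\fm{\mathfrak{m}}\def\fg{\mathfrak{g}}\def\fl{\mathfrak{l}}\def\fz{\mathfrak{z}}
\def\fa{\mathfrak{a}}\def\fn{\mathfrak{n}}
\def\rH{\mathrm{H}}\def\rb{\overline{\rho}}\def\Xb{\overline{X}}
\def\sF{\mathsf{F}}\def\sN{\mathsf{N}}\def\sC{\mathsf{C}}\def\sS{\mathsf{S}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}

\begin{document}
\title[Paramodular level lowering]{Paramodular level lowering in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cohomological cuspidal automorphic representation of $\GSp_4$ over $\QQ$ of paramodular level at $p$ whose mod $l$ Galois representation is unramified at $p\neq l$. We remove $p$ from the level, keeping the weight and the level away from $p$. For odd $l$ the only further assumption is that the residual representation is irreducible over $\QQ(\zeta_l)$. For $l=2$ we assume that it is irreducible and is neither orthogonal nor induced from a quadratic field. No adequacy is needed, and the weight and the level at $l$ are arbitrary. The proof patches the vanishing cycles of the paramodular threefold and applies Mazur's principle at a point of characteristic zero of the patched Hecke algebra.
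\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivations}
Ribet's theorem \cite{Ri} removes a prime $p$ from the level of a modular form which is Steinberg at $p$, provided that its residual Galois representation is irreducible and unramified at $p$. For $\GSp_4$ the role of the Steinberg representation is played by the representations of type IIa. These are the ramified tempered representations with a vector fixed by the paramodular group $\Pa(p)$.

The main theorem of Wang \cite[Theorem 3]{Wa} lowers the level of such a $\pi$, of weight $(k_1,k_2)$ with $k_1\equiv k_2 \bmod 2$ and of neat level, under the following assumptions on the mod $l$ representation $\rb$:
\begin{itemize}
\item $l+1\geq k_1+k_2$, and the image of $\rb$ contains $\GSp_4(\FF_l)$;
\item $\rb$ is rigid, and in particular Fontaine--Laffaille at $l$;
\item $\rb$ is unramified at $p$ with generic Hecke parameters;
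\item the localized cohomology of two Shimura threefolds is concentrated in degree $3$, and for one of them its reduction is a semisimple Galois module.
\end{itemize}
We keep the necessary condition that $\rb$ be unramified at $p$, weaken the condition on the image, and remove all the others.

\subsection{Main results}
\begin{definition}
An irreducible representation $\rb:G_\QQ\to\GSp_4(\overline{\FF}_l)$ is \emph{exceptional} if
\begin{itemize}
\item $l$ is odd and $\rb$ is induced from the quadratic subfield of $\QQ(\zeta_l)$; or
\item $l=2$, and $\rb$ is induced from a quadratic field or preserves a nonzero quadratic form up to scalars.
\end{itemize}
\end{definition}
For odd $l$, the representation $\rb$ is not exceptional exactly when it stays irreducible over $\QQ(\zeta_l)$. For every $l$, it is not exceptional if its image contains $\Sp_4(\FF_l)$. For $l=2$ it is enough to contain $A_6\subset\Sp_4(\FF_2)$.

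\begin{Thm}\label{main}
Let $l$ and $p$ be any two distinct primes. Let $\pi$ be a cuspidal automorphic representation of $\GSp_4(\bA)$ of general type and of weight $k_1\geq k_2\geq 3$, with $\pi_p^{\Pa(p)}\neq0$. Let $U^p\subset\GSp_4(\bA^{\infty p})$ be an open compact subgroup, and let $\tau$ be a finite dimensional smooth representation of $U^p$ with $\Hom_{U^p}(\tau,\pi^{\infty p})\neq0$. Suppose that the mod $l$ representation $\rb_\pi$ is
\begin{enumerate}
\item unramified at $p$;
\item irreducible and not exceptional.
\end{enumerate}
Then there is a cuspidal automorphic representation $\breve\pi$ of general type and of the same weight such that $\rb_{\breve\pi}\cong\rb_\pi$, $\Hom_{U^p}(\tau,\breve\pi^{\infty p})\neq0$, and $\breve\pi_p$ is an unramified principal series.
\end{Thm}

Since $U^p$ need not be neat, the theorem applies to the classical paramodular groups $K(N)$. Packets of general type are stable, so $\breve\pi$ may be taken holomorphic.

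\begin{Cor}
Let $f$ be a cuspidal Siegel eigenform of weight $k_1\geq k_2\geq3$ on $K(Np)$, where $p\nmid Nl$. If its mod $l$ representation is irreducible, not exceptional and unramified at $p$, then this representation comes from an eigenform of the same weight on $K(N)$.
\end{Cor}

Mazur's principle can fail modulo $l$, because Frobenius at $p$ may be degenerate there. We therefore apply it at another point. We patch the spaces of vanishing cycles over many auxiliary primes, and take a generic point $\eta$ of the locus where the monodromy at $p$ vanishes. It has codimension at most $4$. The auxiliary primes need not kill the residual dual Selmer group. We show instead that they control the dual Selmer group, and make the Galois image Zariski dense, outside a locus of codimension greater than $4$. This replaces adequacy. A dimension count then shows that $\eta$ has characteristic zero and that Frobenius at $p$ is generic there. Finally, the component group is governed by cohomology outside the middle degree. We do not need this cohomology to vanish: we show that it is not supported at $\eta$.

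The full analogue of Ribet's theorem would assume irreducibility alone, and we do not prove it. For exceptional $\rb$ our auxiliary primes do not make the locus of induced or orthogonal deformations small. For odd $l$ the reason is that they all split in $\QQ(\zeta_l)$.

\subsection{Survey of level lowering results}
\begin{itemize}
\item Besides \cite{Wa}, the closest work is that of van Hoften \cite{vH}. He proves Mazur's principle at neat paramodular level, for regular weights that are small compared with $l$, when $\rb(\Frob_p)$ has four distinct eigenvalues. The idea of controlling the component group through the Klingen correspondence is his.
\item Sorensen \cite{So} proves a potential level lowering theorem. Automorphy lifting theorems give change of level when the image is adequate, or satisfies a similar condition, and the representation at $l$ is ordinary or potentially diagonalizable; see \cite{GG,BLGGT,Ya}.
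\item For $\GL_2$, Dotto and Thorne \cite{DT} use Mazur's principle modulo high powers of $l$, also when $p\equiv1\bmod l$.
\item Our auxiliary primes are of the kind used by Thorne \cite{Th} and Whitmore \cite{Wh}. The study of patched rings at non-closed points goes back to Skinner--Wiles \cite{SW}; see also \cite{Pan}. We patch with ultrafilters as in \cite{Sc}. We let the similitude vary, as is done with the determinant for $l=2$ in \cite{KW}.
\item The use of the affine complement of the product locus in \S\ref{s:tors} is an idea of Urban mentioned in \cite{MT}. We combine it with an argument in the spirit of \cite{BLR}.
\end{itemize}

\subsection{Notations and conventions}
We write $G=\GSp_4$, $\nu$ for the similitude, and $\fg$ for the Lie algebra of $G$, which has rank $11$. We fix $\mathbb{C}\cong\overline{\QQ}_l$ and a large finite extension $E/\QQ_l$, with integers $\cO$, uniformizer $\lambda$ and residue field $k$. Frobenius elements are geometric. We fix $\Frob_p\in G_{\QQ_p}$ and an inertia element $\sigma_p$ generating the quotient $\ZZ_l(1)$ of inertia. Tate twists that play no role are omitted.

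We put $\rb=\rb_\pi$, and we may assume that $\pi_p$ is ramified. Let $S$ be a finite set of primes containing $l$ and $p$, outside which $U^p$ is the standard hyperspecial subgroup and $\tau$ is trivial.

\section{Automorphic and Galois representations for $\GSp_4$}
Let $V$ be an algebraic representation of $G$ of highest weight $(k_1-3,k_2-3)$. We twist all automorphic representations so that they are cohomological for $V$. A stable lattice in $V$ defines a local system $\VV$ on the Siegel threefold $X_U$.

Let $\TT$ be the spherical Hecke algebra over $\cO$ away from $S$ and the level, and let $P_v\in\TT[X]$ be the monic Hecke polynomial of degree $4$. Let $\fm$ be the maximal ideal attached to $\rb$ and its similitude. Let $\cA$ be the set of finite parts $\Pi$ of the cuspidal representations of general type which are cohomological for $V$ and belong to $\fm$. As in \cite{Wa,vH}, we use Arthur's classification \cite{GeT}. For the next theorem see \cite{We,Mok,RS}, and the accounts in \cite[\S2.7]{BCGP} and \cite[\S\S2--3]{vH}.

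\begin{theorem}\label{gal}
Each $\Pi\in\cA$ has a Galois representation $\rho_\Pi:G_\QQ\to G(\overline{\QQ}_l)$, and the following hold.
\begin{enumerate}
\item For every prime $v$, the representation $\Pi_v$ is essentially tempered, and the Frobenius semisimple Weil--Deligne representation of $\rho_\Pi$ at $v$ is the parameter \cite{GT} of $\Pi_v\otimes|\nu|^{-3/2}$. At $l$ the representation $\rho_\Pi$ is de Rham, of a regular Hodge type that depends only on $V$.
\item The group $\rH^i(X_{U,\overline\QQ},\VV\otimes\overline{\QQ}_l)_\fm$ is zero for $i\neq3$, and is $\bigoplus_{\Pi\in\cA}\Pi^U\otimes\rho_\Pi$ for $i=3$.
\item If $\Pi_p^{\Pa(p)}\neq0$, then $\Pi_p$ is an unramified principal series or is of type $\mathrm{IIa}$. In the second case $\Pi_p^{\Pa(p)}$ is a line. Let $\beta$ be the eigenvalue on this line of $p$ times the Atkin--Lehner operator. Then $\rho_\Pi(\Frob_p)$ has similitude $p\beta^2$ and has $\beta$ as a simple eigenvalue, and the image of $\rho_\Pi(\sigma_p)-1$ is the corresponding eigenline.
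\end{enumerate}
\end{theorem}

Let $G'=\mathrm{GU}_2(B)$, where $B$ is the quaternion algebra ramified at $p$ and $\infty$. The building of $G'(\QQ_p)$ is a tree with valencies $p^2+1$ and $p+1$. The parahoric subgroups at the two kinds of vertices give two Shimura sets of level $U^p$ away from $p$, which we call $\Sigma$ and $\Sigma'$ respectively. We write $\cC(\Sigma,\VV)$ for the algebraic modular forms on $\Sigma$. Summing over neighbours defines $\sS:\cC(\Sigma',\VV)\to\cC(\Sigma,\VV)$, and $\sS^t$ in the other direction. Put $\cT=\sS\sS^t$.

\begin{theorem}\label{JL}
Compatibly with the Hecke operators away from $p$,
\[
\cC(\Sigma,\VV)_\fm\otimes\overline{\QQ}_l\cong\bigoplus_{\Pi\in\cA,\ \Pi_p\text{ of type }\mathrm{IIa}}(\Pi^p)^{U^p},
\]
where only those $\Pi_p$ with a $\Pa(p)$-fixed vector are counted. On the summand of $\Pi$, the operator $\cT$ acts by $p\beta^{-1}\tr\rho_\Pi(\Frob_p)$.
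\end{theorem}
\begin{proof}
The decomposition is the Jacquet--Langlands correspondence of R\"osner--Weissauer \cite[\S\S11--12]{RW}; see also \cite{DPRT,vH}. If $\Pi_p=\chi\mathrm{St}\rtimes\sigma$, its transfer is the unramified principal series $(\chi\circ\mathrm{Nrd})\rtimes\sigma$. By the Satake transform on the tree, $\cT$ acts on the spherical vector by $p^2+p+p^{3/2}(\chi(p)+\chi(p)^{-1})$. The Frobenius eigenvalues are $\beta$, $p\beta$ and $p^{1/2}\chi(p)^{\pm1}\beta$, which gives the formula.
\end{proof}

We also use the following standard fact.
\begin{lemma}\label{bdry}
For neat $U$ and $\cF=\VV$, $\VV/\lambda^j$ or $\VV\otimes E/\cO$, we have $\rH^i_c(X_U,\cF)_\fm=\rH^i(X_U,\cF)_\fm$. The same holds for $\VV^\vee$ and the dual maximal ideal.
\end{lemma}
\begin{proof}
With finite coefficients, the cohomology of the Borel--Serre boundary is built from that of the Levi subgroups $\GL_2\times\GL_1$ and $\GL_1^3$, and $\TT$ acts through the Satake maps. So each of its eigensystems has a Galois representation which is a sum of representations of dimension at most $2$. But $\rb$ is irreducible.
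\end{proof}

\section{Vanishing cycles on the paramodular Siegel threefold}\label{s:van}
In this section the level away from $p$ is neat.

\subsection{The Klingen correspondence}
Let $X_H$, $X_\Pa$ and $X_\Kl$ be the models over $\ZZ_p$ with hyperspecial, paramodular and Klingen level at $p$. A bar denotes the geometric special fiber. The scheme $X_\Kl$ classifies principally polarized abelian surfaces $A$ with a subgroup $\mathsf H$ of order $p$. It has proper maps $p_1:X_\Kl\to X_H$ and $p_2:X_\Kl\to X_\Pa$, given by $A$ and $A/\mathsf H$. We recall the following from \cite{Yu1,Yu2,GeTi,vH}.
\begin{enumerate}
\item $X_\Pa$ is regular. It is smooth outside a finite set of ordinary quadratic singularities, and this set is identified with $\Sigma$.
\item $X_\Kl$ is semistable. Its special fiber is the union of two smooth threefolds $X^e$ and $X^m$, on which $\mathsf H$ is killed by Verschiebung and by Frobenius respectively. They meet in a smooth surface $X^a$. The two normal bundles of $X^a$ are $\cL^{p-1}$ and $\cL^{1-p}$, where $\cL$ is the Oort--Tate bundle of $\mathsf H$.
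\item Over $\Xb_\Pa-\Sigma$, the map $p_2$ is an isomorphism on $X^e$ and a universal homeomorphism on $X^m$. The reduced fiber over $\sigma\in\Sigma$ is a curve $C_\sigma\cong\PP^1$ in $X^a$, on which $\cL$ has degree $\pm1$.
\item The superspecial points of $\Xb_H$ are identified with $\Sigma'$. The reduced fiber of $p_1$ over $x\in\Sigma'$ is a curve $E_x\cong\PP^1$ in $X^a$. Over any other supersingular point it is a single point. The $C_\sigma$ and the $E_x$ make up the supersingular locus of $\Xb_\Kl$, and they meet according to the tree of $G'(\QQ_p)$.
\end{enumerate}
To see (3) on both components, note that the fiber of $p_2$ over a surface $A'$ with polarization $\lambda'$ consists of the subgroups of order $p$ of $A'[p]/\ker\lambda'$, such a subgroup being dual to $\mathsf H$. This quotient is $\alpha_p^2$ at the points of $\Sigma$. Elsewhere it is isomorphic to the $p$-torsion of an elliptic curve.

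Let $\cF$ be a torsion automorphic local system. Taking degrees on the curves $C_\sigma$ gives a map $\deg:\rH^2(X^e,\cF)\to\cC(\Sigma,\cF)$.

\begin{proposition}\label{flop}
There are integers $c_0$ and $c_1\neq0$, depending only on $p$, with the following property. If $\delta=c_0+c_1\cT$, then $\delta\circ\deg$ factors Hecke equivariantly through $\rH^2(\Xb_H,\cF)^{\oplus2}$.
\end{proposition}
\begin{proof}
Let $c\in\rH^2(X^e,\cF)$. By (3) and purity, $\rH^2(X^e,\cF)$ and $\rH^2(X^m,\cF)$ are both equal to $\rH^2(\Xb_\Pa-\Sigma,\cF)$. Let $c'$ be the class on $X^m$ that corresponds to $c$. Write $u,u'$ for the degrees of $c,c'$ on the $C_\sigma$, and $w,w'$ for their degrees on the $E_x$. The integers introduced below depend only on $p$, because the prime-to-$p$ Hecke correspondences are \'etale and are transitive on incident pairs $(\sigma,x)$.

Over the strict henselization of $\Xb_\Pa$ at $\sigma$, a class of degree two on $X^e$ or $X^m$ is determined by its degree on $C_\sigma$. Hence $u'=-\kappa u$, with a constant $\kappa\in\ZZ_l^\times$ that can be computed with $\ZZ_l$-coefficients. The class of $X^a$ in $X^e$ corresponds to a positive multiple of the class of $X^a$ in $X^m$. By (2) and (3), these two classes have opposite and nonzero degrees on $C_\sigma$. So $\kappa$ is a positive integer.

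The restrictions of $c$ and $c'$ to $X^a$ agree away from the $C_\sigma$. They therefore differ by $\sum n(\sigma)[C_\sigma]$ for some $n\in\cC(\Sigma,\cF)$. Let $s$ be the self-intersection of $C_\sigma$ in $X^a$, and let $i>0$ be its local intersection number with an incident $E_x$. Then $(1+\kappa)u=sn$ and $w-w'=i\,\sS^tn$. Thus
\[
s(w-w')=i(1+\kappa)\,\sS^tu.
\]

By (4), the fiber product $C_\sigma\times_{\Xb_H}X^e$ has pure dimension one. Its components are $C_\sigma$ and the incident curves $E_x$. The refined pullback of $[C_\sigma]$ under $p_1$ therefore contains them with positive multiplicities $a$ and $b$ \cite[\S7.1]{Fu}. Define $a',b'>0$ in the same way on $X^m$. By the projection formula, the degrees of $p_{1*}c$ and $p_{1*}c'$ along the maps $C_\sigma\to\Xb_H$ are
\[
r=au+b\,\sS w,\qquad r'=-a'\kappa u+b'\,\sS w'.
\]
Hence $s(b'r-br')=\bigl(s(ab'+a'b\kappa)+bb'i(1+\kappa)\cT\bigr)u$. The left side depends only on $(p_{1*}c,p_{1*}c')$.
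\end{proof}

\subsection{The Picard--Lefschetz formula}
By \cite[Corollary 4.6]{LS}, nearby cycles compute the cohomology of the generic fibers of our models, with or without compact support. Let $\Phi=\bigoplus_{\sigma\in\Sigma}R^3\Phi_\sigma(\VV)$ be the space of vanishing cycles. There is an exact sequence
\[
\rH^3_c(X_{\Pa,\overline\QQ},\VV)\xrightarrow{\ \can\ }\Phi\xrightarrow{\ \alpha\ }\rH^4_c(\Xb_\Pa,\VV)=\rH^4_c(X^e,\VV).
\]
Both $R^3\Phi_\sigma$ and $\rH^4_{C_\sigma}(X^e)$ are identified with $\rH^3$ of the punctured strict henselization of $\Xb_\Pa$ at $\sigma$. For the first this holds because a vanishing cycle of odd dimension has self-intersection zero. This identifies $\Phi$ with $\cC(\Sigma,\VV)$, and $\alpha$ with the Gysin map of the curves $C_\sigma$, as in \cite{vH}.

By the Picard--Lefschetz formula \cite[XV]{SGA7} we have $\sigma_p-1=\var\circ\can$, for a map $\var:\Phi\to\rH^3_c(X_{\Pa,\overline\QQ},\VV)$. Since $X_\Pa$ is regular, $\var$ is a constant unit times the transpose of the map $\can$ for $\VV^\vee$ and ordinary cohomology.

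Let $L$ be the torsion-free quotient of $\rH^3_c(X_{\Pa,\overline\QQ},\VV)_\fm$, and put
\begin{equation}\label{W}
W=\rH^2(X_{H,\overline\QQ},\VV\otimes E/\cO)_\fm\oplus\rH^4_c(X_{H,\overline\QQ},\VV)_\fm.
\end{equation}
This is a finite group, by Theorem \ref{gal} and Lemma \ref{bdry}.

\begin{corollary}\label{comp}
Let $t\in\TT$ annihilate $W$. Then $t\delta\,\Phi_\fm\subset\can(L)$. If $y\in\Phi_\fm\otimes E$ and $\var(y)\in L$, then $t\delta y\in\Phi_\fm$.
\end{corollary}
\begin{proof}
The map $\alpha$ is Pontryagin dual to $\deg$ for $\VV^\vee\otimes E/\cO$, and $\delta$ is self-adjoint. By Proposition \ref{flop}, $\alpha\circ\delta$ factors through $\rH^4_c(\Xb_H,\VV)^{\oplus2}$. This proves the first claim.

Now dualize the exact sequence for $\VV^\vee$, using Lemma \ref{bdry}. We find that the kernel of $\var:\Phi_\fm\otimes E/\cO\to\rH^3_c(X_{\Pa,\overline\QQ},\VV\otimes E/\cO)$ is the image of $\deg$ on $\rH^2(X^e,\VV\otimes E/\cO)_\fm$. This kernel contains the class of $y$, and it is killed by $t\delta$.
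\end{proof}

\section{Cohomology outside the middle degree}\label{s:tors}
\begin{lemma}\label{humbert}
The module $W$ of \eqref{W} has the following properties.
\begin{enumerate}
\item $P_v(\Frob_v)=0$ on $W$ for all primes $v$ outside $S$ and the level.
\item As a $G_{\QQ^{\mathrm{ab}}}$-module, $W$ is a subquotient of a lattice in a sum of representations $r_1\otimes r_2$, with $r_i:G_{\QQ^{\mathrm{ab}}}\to\SL_2(\overline\QQ_l)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both properties are compatible with Poincar\'e duality. By Lemma \ref{bdry} it suffices to treat the localization of $\rH^2_c(X_{H,\overline\QQ},\cF)$, for $\cF=\VV/\lambda^j$ and $\cF=\VV^\vee/\lambda^j$. The group $\Sp_4(\ZZ)$ has virtual cohomological dimension $4$, so $\rH^1_c$ vanishes for all local systems. Pullback along finite \'etale covers is therefore injective on $\rH^2_c$. So we may take a principal level $M\geq3$ and constant coefficients. Then (1) is the Eichler--Shimura relation \cite[VII.4]{FC}; for torsion coefficients see \cite{DHKZ}.

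Let $Y\subset X(M)_{\overline\QQ}$ be the locus of products of elliptic curves. Its complement is finite over the moduli space of smooth curves of genus $2$, which is affine \cite{Ig}. Hence $\rH^2_c(X(M))$ injects into $\rH^2_c(Y)$. Over $\QQ(\zeta_M)$, the surface $Y$ is a disjoint union of products of two open modular curves. By the K\"unneth formula, $\rH^2_c(Y)$ is a sum of tensor products of their groups $\rH^1_c$. These groups are torsion free with $\cO$-coefficients. With $\overline\QQ_l$-coefficients, they are sums of trivial representations of $G_{\QQ^{\mathrm{ab}}}$ and two dimensional ones of trivial determinant. This gives (2).
\end{proof}

Now take any sequence of neat levels. We obtain Hecke algebras $\TT_n$, modules $W_n$, and their annihilators $\fa_n\subset\TT_n$. Put $\Gamma'=\prod_nG_{\QQ^{\mathrm{ab}}}$.

\begin{proposition}\label{tors}
Let $\theta:\prod_n\TT_n\to K$ be a homomorphism to a field, and let $\rho:\Gamma'\to\Sp_4(K)$ have Zariski dense image. Suppose that for each $\gamma=(\gamma_n)\in\Gamma'$ there are good primes $v_n$ such that $\gamma_n$ acts on $W_n$ as a Frobenius element at $v_n$, and $\theta((P_{v_n})_n)$ is the characteristic polynomial of $\rho(\gamma)$. Then $\theta(\prod_n\fa_n)\neq0$.
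\end{proposition}
\begin{proof}
Suppose not. Then $\theta$ factors through the image $\mathbf T'$ of $\prod\TT_n$ in $\prod\End(W_n)$. Let $\mathbf A$ be the subring generated by $\mathbf T'$ and $\Gamma'$. By Lemma \ref{humbert}, $\mathbf A$ satisfies the standard identity of degree $8$, and every element of $\Gamma'$ is integral over $\mathbf T'$. By Shirshov's theorem, $\mathbf A$ is a filtered union of finite $\mathbf T'$-algebras containing $\mathbf T'$. Thus $\mathbf A\otimes_{\mathbf T'}K\neq0$. By Kaplansky's theorem, a simple quotient of this ring is finite over its center. (See \cite{Ro} for both theorems.) After enlarging $K$ to an algebraically closed field, we obtain an irreducible representation $r:\Gamma'\to\GL_m(K)$ through $\mathbf A$. The characteristic polynomial of $\rho(\gamma)$ kills $r(\gamma)$ for all $\gamma$.

Let $H$ and $H_r$ be the Zariski closures of the images of $(\rho,r)$ and of $r$. The kernel of $H\to H_r$ is a normal subgroup of $\Sp_4$, and all its elements have the eigenvalue $1$. So it is finite, and $\dim H_r\geq10$.

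Consider the words of length at most $d$ in $s$ letters as matrix valued functions on $(\SL_2\times\SL_2)^s$, through the tensor product representation. They span a free $\cO$-module of rank $O(d^{6s})$. By Lemma \ref{humbert}(2), every linear relation among them holds for $r$, hence on $H_r^s$. So the same words span a space of functions on $H_r^s$ of dimension $O(d^{6s})$.

Now substitute for $m^2$ of the letters fixed elements of $H_r$ that span the matrix algebra. Let $e_{ij}$ be the matrix units. Since $e_{1i}ge_{j1}=g_{ij}e_{11}$, the span then contains $fe_{11}$ for every polynomial $f$ of degree less than $d/2$ on $H_r^{s-m^2}$. Hence $(s-m^2)\dim H_r\leq6s$ for all large $s$. So $\dim H_r\leq6$, a contradiction.
\end{proof}

\section{Auxiliary primes without adequacy}\label{s:aux}
This section is Galois theoretic. It uses only that $\rb$ is irreducible and not exceptional.

\subsection{Auxiliary primes}
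Put $F_n=\QQ(\zeta_{l^n},v^{1/l^n}:v\in S)$ and $F_\infty=\bigcup F_n$. An \emph{auxiliary set} for $g\in G(k)$ is a non-empty set $A$ of eigenvalues of $g$ that is disjoint from $\nu(g)A^{-1}$. For a lift of $g$ to a complete local ring, Hensel's lemma decomposes the standard representation as
\[
V_A\oplus V'\oplus V_{\nu(g)A^{-1}},
\]
where $V_A$ is isotropic of rank $1$ or $2$. We call $A$ \emph{Lagrangian} if this rank is $2$. The stabilizer of the decomposition is a Levi subgroup $\widehat M$, and its center $Z$ is a split torus of rank $2$. Let $\fl$ and $\fz$ be their Lie algebras. The natural complement of $\fl$ in $\fg$ is $\widehat M$-stable, and $\mathrm{Ad}(g)-1$ is invertible on it.

Let $\mathcal I$ be the finite set of quadratic characters $\chi$ of $G_\QQ$ such that $\rb$ is induced from $\ker\chi$. It is empty if $l=2$.

\begin{lemma}\label{exist}
There is $\gamma\in G_{F_\infty}$ such that $\rb(\gamma)$ has an auxiliary set, which is Lagrangian if $l=2$. For each $\chi\in\mathcal I$ there is such a $\gamma$ with $\chi(\gamma)=-1$.
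\end{lemma}
\begin{proof}
Write $\overline V$ for the space of $\rb$. Let first $l=2$, and view the projective image of $\rb$ in $\Sp_4(\overline\FF_2)$. Its elements of odd order come from $G_{F_\infty}$. If they all had the eigenvalue $1$, Brauer characters would give $[\wedge^2\overline V]+2[\mathbf 1]=2[\overline V]$. This contradicts irreducibility. An element without the eigenvalue $1$ has a Lagrangian auxiliary set.

Let $l$ be odd. Let $H\subset\Sp_4(\overline\FF_l)$ be the preimage of the projective image of $G_{F_\infty}$. It is irreducible, because $F_\infty/\QQ(\zeta_l)$ is a pro-$l$ extension and $l\nmid4$. An element without an auxiliary set has all its eigenvalues equal to $\pm1$. Suppose that this holds for all of $H$. A Sylow $2$-subgroup is then elementary abelian, so it has order at most $4$. Hence $H/\pm1$ has a normal $l$-subgroup of index at most $2$, contrary to irreducibility.

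Let $\chi\in\mathcal I$. It is nontrivial on $H$, since the only quadratic subfield of $F_\infty$ lies in $\QQ(\zeta_l)$. On $H_0=H\cap\ker\chi$ we have $\overline V=V_1\oplus V_2$ with $V_i$ irreducible. If the claim fails, every $l$-regular $h\notin H_0$ has $h^2=1$. Let $\mathrm{As}$ be the tensor induction of $V_1$ to $H$. Its Brauer character is $2$ at all such $h$, so
\[
[\mathrm{As}]-[\mathrm{As}\otimes\chi]=2[\mathbf 1]-2[\chi].
\]
Thus $V_1\otimes V_2$ has at least two trivial constituents. It is semisimple by \cite{Se}, since $\dim V_1+\dim V_2<l+2$. This contradicts Schur's lemma.
\end{proof}

An \emph{auxiliary prime of level $n$} is a prime $q\notin S$ that splits completely in $F_{2n}$, together with a Frobenius element $\phi_q$ and an auxiliary set for $\rb(\phi_q)$. A deformation $\rho$ of $\rb$ is \emph{allowed at $q$} if $\rho(I_q)$ lies in the torus $Z$ attached to $\rho(\phi_q)$. Among allowed deformations, the ones unramified at $q$ are cut out by two equations.

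A \emph{system} $Q$ is a finite set of sequences $(q_n)_n$. Here $q_n$ is an auxiliary prime of level $n$, and $\rb(\phi_{q_n})$ and its auxiliary set do not depend on $n$. For each $n$ we require the $|Q|$ primes to be distinct, and we call their set $Q_n$. Let $R_n(Q)$ be the universal ring for the deformations of $\rb$ to $G$ which are unramified outside $S\cup Q_n$ and allowed at $Q_n$. The similitude is not fixed. We choose a universal representation $\rho_n$. The embedding dimension of $R_n(Q)$ is bounded independently of $n$.

\subsection{Passage to the limit}
Fix a non-principal ultrafilter on the positive integers. The phrase ``almost all $n$'' refers to it. Let $A_n$ be quotients of a fixed ring $\cO[[x_1,\dots,x_g]]$. Modulo each power of the maximal ideal, $A_n$ is the same quotient for almost all $n$. These quotients define a quotient $A_\infty$ of $\cO[[x_1,\dots,x_g]]$, with a homomorphism $\lim:\prod A_n\to A_\infty$. The same construction applies to modules with a bounded number of generators. It commutes with quotients by a bounded number of elements.

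We obtain a ring $R(Q)=R_\infty(Q)$ and a representation $\rho:\Gamma\to G(R(Q))$ of the abstract group $\Gamma=\prod_nG_\QQ$. Continuous representations of $G_\QQ$ are extended to $\Gamma$ by taking limits. Put $\Gamma_\infty=\prod_nG_{F_\infty}$ and $\cX(Q)=\Spec R(Q)/\lambda$. Let $\cE(Q)\subset\cX(Q)$ be the union of the following closed subsets:
\begin{itemize}
\item the locus $\cE_0$ where inertia at every member of $Q$ acts by scalars;
\item for $\chi\in\mathcal I$, the locus $\cE_\chi$ where $\tr\rho$ vanishes outside $\ker\chi$.
\end{itemize}

\begin{lemma}\label{dense}
If $\eta\in\Spec R(Q)$ specializes to a point of $\cX(Q)-\cE(Q)$, then the Zariski closure of $\rho_\eta(\Gamma)$ contains $\Sp_4$.
\end{lemma}
\begin{proof}
Let $H$ be the product of this closure with the scalars. It is irreducible, so $H^\circ$ is reductive. A subgroup of index $2$ cannot act reducibly. Otherwise the same would hold for $\rb$, the subgroup would be cut out by some $\chi\in\mathcal I$, and the specialization would lie in $\cE_\chi$. In characteristic $2$, the group $H$ preserves no nonzero quadratic form up to scalars, since this property also passes to $\rb$.

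Some inertia element is not scalar at the specialization. It lies in a torus $Z$ and is residually trivial, so in characteristic $l$ none of its powers is scalar. Therefore $H^\circ$ contains a semisimple element $z$ which has a repeated eigenvalue and has infinite order modulo scalars.

Suppose that $H^\circ$ has two or four isotypic components. Then $H$ permutes two planes, where in the second case we pair the four lines by the symplectic form. This was excluded above. Suppose next that $H^\circ$ is isotypic and reducible. Then $H$ preserves a tensor decomposition into two planes, and $H^\circ$ acts through the first. In characteristic $2$ this gives a quadratic form preserved up to scalars. In other characteristics the second plane is orthogonal, and its two isotropic lines give a reducible subgroup of index at most $2$.

So $H^\circ$ is irreducible. Irreducible representations of $\SL_2$ have distinct weights, so the existence of $z$ shows that $H^\circ$ has semisimple rank $2$. Its derived group is then $\Sp_4$ or $\SL_2\otimes\SL_2$. The latter is symplectic only in characteristic $2$, where its normalizer preserves a quadratic form up to scalars.
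\end{proof}

\begin{lemma}\label{small}
There is a system $Q_1$ such that $\dim\cE(Q)<2|Q|-4$ for all systems $Q\supset Q_1$.
\end{lemma}
\begin{proof}
Fix $m>\dim\cX(\emptyset)+4$. By Lemma \ref{exist} and the Chebotarev theorem, we can choose $Q_1$ with $|Q_1|\geq m$ as follows: for each $\chi\in\mathcal I$ it has $m$ members $q$ with $\chi(q)=-1$ and with a one-element auxiliary set $\{a\}$.

On $\cE_\chi$ we have $\rho\cong\rho\otimes\chi$ at every point. At such a member $q$, this isomorphism commutes with inertia and exchanges the residual eigenvalues $a$ and $-a$ of $\phi_q$. So inertia acts by the same scalar on $V_A$ and on another block. As $l$ is odd and inertia is residually trivial, it acts by scalars on the whole space. Thus a single equation makes $\rho$ unramified at $q$.

Consequently $2|Q|-m$ equations cut $\cE_\chi$ down to a subset of $\cX(\emptyset)$. For $\cE_0$, $|Q|$ equations do so. The lemma follows from Krull's theorem.
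\end{proof}

\subsection{The dual Selmer module}
Let $B$ be a finite $R_n(Q)/l^n$-module. Consider the continuous cocycles $c:G_{\QQ,S\cup Q_n}\to\fg^*(1)\otimes B$ such that, for all $q\in Q_n$, the set $c(I_q)$ annihilates $\fl$ and $c(\phi_q)$ annihilates $\fz$. This is a left exact functor of $B$, and its value on $k$ has bounded dimension. So it is $\Hom(D_n,B)$ for a module $D_n$ with a bounded number of generators. In the limit we obtain a finitely generated $R(Q)$-module $D(Q)$. It is generated by the coordinates of the values of a cocycle $c^{\mathrm{univ}}:\Gamma\to\fg^*(1)\otimes D(Q)$.

Let $R^{\mathrm{loc}}$ be the completed tensor product of the universal lifting rings of $\rb$ at the places $v\in S\cup\{\infty\}$. Let $R^\square_n$ be the power series ring over $R_n(Q)$, in $11(|S|+1)$ variables, which parametrizes a residually trivial element $g_v\in G$ for each of these places. The liftings $g_v^{-1}\rho_ng_v$ make it an $R^{\mathrm{loc}}$-algebra. Let $R^\square$ be the limit, and let $\Omega$ be its module of continuous differentials over $R^{\mathrm{loc}}$. The \emph{rank} of a module at a point is the dimension of its fiber there.

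\begin{lemma}\label{GW}
At each one dimensional prime of $R^\square$, the rank of $\Omega$ is at most the rank of $D(Q)$ plus $2|Q|-10$.
\end{lemma}
\begin{proof}
Let $B$ be a finite $R^\square$-module. It is an $R_n^\square/l^n$-module for almost all $n$. We define local conditions for $\fg\otimes B$. At $v\in S\cup\{\infty\}$ take $\cL_v=0$. At $q\in Q_n$ the cohomology of $\fg\otimes B$ is that of $\fl\otimes B$, on which inertia acts trivially. There we take for $\cL_q$ the classes that map $I_q$ into $\fz\otimes B$.

Write $h^i$ for lengths of cohomology groups. Then $\cL_q$ has length $h^0(\QQ_q,\fg\otimes B)+2\len B$. It contains the unramified classes and the image of $\rH^1(\QQ_q,\fz\otimes B)$. So the cocycles that represent dual Selmer classes lie in $\Hom(D_n,B^\vee)$. Counting coboundaries gives
\[
\len\Hom(D_n,B^\vee)\geq h^1_{\cL^\perp}+11\len B-h^0(\QQ,\fg^*(1)\otimes B^\vee).
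\]
A derivation $R_n^\square\to B$ over $R^{\mathrm{loc}}$ is a Selmer class together with trivializations at $S\cup\{\infty\}$. So
\[
\len\Hom(\Omega,B)\leq h^1_\cL+\sum_{v\in S\cup\{\infty\}}h^0(\QQ_v,\fg\otimes B).
\]
We have $h^0(\QQ,\fg\otimes B)=\len B$. The Greenberg--Wiles formula \cite[\S2.3]{DDT} now gives
\[
\len\Hom(\Omega,B)\leq\len\Hom(D(Q),B^\vee)+(2|Q|-10)\len B.
\]
Let $\cO'$ be the normalization of the quotient by the given prime, with uniformizer $\varpi$. Take $B=\cO'/\varpi^j$ and let $j$ tend to infinity.
\end{proof}

An \emph{auxiliary pair} $(\gamma,A)$ consists of $\gamma\in\Gamma_\infty$ and an auxiliary set $A$ for $\rb(\gamma)$. It defines a summand $\fz_{\gamma,A}$ of $\fg\otimes R(Q)$. Let $\overline D(Q)$ be the quotient of $D(Q)$ by the elements $\langle c^{\mathrm{univ}}(\gamma),z\rangle$, for all auxiliary pairs and all $z\in\fz_{\gamma,A}$.

\begin{proposition}\label{detect}
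At each one dimensional prime $\xi\in\cX(Q)-\cE(Q)$, the rank of $\overline D(Q)$ is at most $11+|S|$.
\end{proposition}
\begin{proof}
Let $K$ be the residue field of $\xi$, which is a local field of characteristic $l$. A linear form on the fiber is determined by the associated cocycle $c:\Gamma\to\fg^*(1)\otimes K$, and $c(\gamma)$ annihilates $\fz_{\gamma,A}$ for all auxiliary pairs. Let $P=\Gamma_\infty\cap\ker\rb$. It is normal in $\Gamma$, and $\Gamma/P$ is virtually solvable. By Lemma \ref{dense}, $P$ has Zariski dense image in $\PGSp_4$.

Fix a pair $(\gamma_0,A)$ given by the first assertion of Lemma \ref{exist}. Then $(\gamma,A)$ is an auxiliary pair for all $\gamma\in\gamma_0P$. The form $d\nu$ is nonzero on $\fz$, and the conjugates of $\fz$ span $\fg$. For odd $l$ this holds because $\fg$ is the sum of the scalars and the simple module $\mathfrak{sp}_4$. For $l=2$, the algebra $\fz$ contains $\mathrm{diag}(1,1,0,0)$. On this element $d\nu$, a long root and a short root all take the value $1$. So the span contains all root spaces, hence all coroots, hence all of $\fg$. Thus
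\begin{equation}\label{span}
\text{no nonzero $G$-submodule of $\fg^*$ annihilates $\fz$.}
\end{equation}

\emph{Step 1.} Over $\overline K$, let $\widehat H$ be the Zariski closure of $(c,\rho_\xi)(P)$ in $\fg^*\rtimes\PGSp_4$. Let $\cN$ be the reduced kernel of $\widehat H\to\PGSp_4$. We show that $\cN$ is finite.

Consider pairs $(y,g)$ where $g$ has four distinct eigenvalues. The maximal torus containing $g$ lies in finitely many conjugates of $\widehat M$. The condition that $y$ annihilate one of the corresponding conjugates of $\fz$ is closed on such pairs. It holds for the pairs that come from $\gamma_0P$, hence for all such pairs in the coset $(c,\rho_\xi)(\gamma_0)\widehat H$. The fiber of this coset over $g$ contains a coset of $\cN^\circ$. Being irreducible, that coset annihilates a single conjugate of $\fz$. So does the linear span of $\cN^\circ$, which is a submodule. By \eqref{span}, $\cN^\circ=0$.

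\emph{Step 2.} Now $\widehat H^\circ\to\PGSp_4$ is an isogeny, and $\widehat H^\circ$ is semisimple. The Lie algebra of the scheme theoretic kernel is a submodule of $\fg^*$. Its part of weight zero lies in the Lie algebra of a maximal torus of $\widehat H^\circ$ and consists of nilpotent elements, so it is zero. The submodule therefore annihilates a Cartan subalgebra, and it is zero by \eqref{span}. The kernel is thus \'etale, central and unipotent, hence trivial.

So $\widehat H^\circ$ is the graph of an algebraic cocycle. There is an exact sequence
\[
0\to\overline K\,d\nu\to\fg^*\to\mathrm{Sym}^2(\overline K^4)\to0,
\]
and both ends are induced modules for $\Sp_4$. Hence $\rH^1(\Sp_4,\fg^*)=0$, and $\mathrm{Sym}^2(\overline K^4)$ has no invariants \cite[II.4.13]{Ja}. After changing $c$ by a coboundary we have $c(P)\subset\cN$. The finite group $\cN$ consists of invariants, so it lies in $\overline K\,d\nu$. Since $P$ is normal, $c$ modulo $d\nu$ takes values in the $P$-invariants of $\mathrm{Sym}^2(\overline K^4)$. So $c(\Gamma)\subset\overline K\,d\nu$. As $d\nu$ is nonzero on $\fz$, the cocycle $c$ vanishes on $\gamma_0P$, and therefore on $P$. These conditions on the coboundary are linear, so it can be chosen over $K$.

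\emph{Step 3.} Scale $c$ and the coboundary so that they are integral. Modulo each power of the uniformizer, the modified cocycle is a limit of continuous cocycles $c_n$ of $G_\QQ$. For almost all $n$, the cocycle $c_n$ is a multiple of $d\nu$ and factors through $\Gal(F_\infty(\rb)/\QQ)$. This is a topologically finitely generated quotient of $G_{\QQ,S}$, so there are only finitely many possible $c_n$. Hence the modified cocycle comes from a continuous cocycle $G_{\QQ,S}\to K(1)$.

Put $h=1$ if $l=2$, and $h=0$ otherwise. By Kummer theory, $\rH^1(G_{\QQ,S},K(1))$ has dimension $|S|+h$. The coboundaries in $\fg^*(1)\otimes K$ have dimension at most $11-h$, since $d\nu$ is invariant when $l=2$. The sum is at most $11+|S|$.
\end{proof}

\subsection{The dimension estimate}
\begin{theorem}\label{estimate}
There is a system $Q$ with the following property. Let $Y\subset\Spec R(Q)$ be an integral closed subscheme of dimension at least $2|Q|-3$. Let $\eta$ be its generic point and $Y^\square$ its preimage in $\Spec R^\square$. Then
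\begin{enumerate}
\item the Zariski closure of $\rho_\eta(\Gamma)$ contains $\Sp_4$;
\item the image of $R^{\mathrm{loc}}$ in $\cO(Y^\square)$ has dimension at least $\dim Y-2|Q|+10|S|+10$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $Q_1$ as in Lemma \ref{small}. Since $D(Q_1)$ is noetherian, finitely many auxiliary pairs $(\gamma,A)$ suffice to define $\overline D(Q_1)$. For each of them, the Chebotarev theorem gives new auxiliary primes $q_n$ of level $n$ with auxiliary set $A$, such that $\rho_n$ and the universal cocycle take the same values on $\phi_{q_n}$ and on $\gamma_n$ modulo the $n$th power of the maximal ideal. Let $Q_2$ be the resulting system, and put $Q=Q_1\cup Q_2$.

The subscheme $\cX(Q_1)$ of $\cX(Q)$ is cut out by $2|Q_2|$ equations. Over it, a cocycle maps the inertia group at a member of $Q_2$ into the Frobenius invariants, which lie in the summand $\fl^*$. So the cocycles classified by $D(Q)$ are unramified at $Q_2$ there, and $D(Q)$ restricts to $\overline D(Q_1)$ on $\cX(Q_1)$.

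Let $\cB\subset\cX(Q)$ be the closed locus where $D(Q)$ has rank greater than $11+|S|$. The punctured spectrum of $R(Q)$ is Jacobson, so Proposition \ref{detect} gives $\cB\cap\cX(Q_1)\subset\cE(Q_1)$. Hence $\dim(\cB\cup\cE(Q))<2|Q|-4$.

Since $\dim(Y\cap\cX(Q))\geq2|Q|-4$, there is a one dimensional prime $\xi\in Y\cap\cX(Q)$ outside $\cB\cup\cE(Q)$. Lemma \ref{dense} gives (1). Apply Lemma \ref{GW} at the point above $\xi$ where all $g_v=1$. By semicontinuity, the generic rank of $\Omega$ on $Y^\square$ is at most $2|Q|+|S|+1$.

For a complete noetherian local domain $A$ over $\cO$ with finite residue field, the continuous differentials of $A$ over $\cO$ have generic rank $\dim A/\lambda$. So for an inclusion $A\subset A'$ of such domains, $\dim A'-\dim A$ is at most the generic rank of the relative differentials. As $\dim Y^\square=\dim Y+11(|S|+1)$, this gives (2).
\end{proof}

\section{Mazur's principle at auxiliary level}\label{s:mazur}
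From now on we suppose that the conclusion of Theorem \ref{main} is false. We fix $Q$ as in Theorem \ref{estimate}.

\subsection{Level structures}
For $q\in Q_n$, let $P_q$ be a parabolic subgroup of $G$ whose Levi factor $M\cong\GL_2\times\GL_1$ is dual to $\widehat M$. Let $U_0(q)$ be its parahoric subgroup. Let $U_1(q)$ be the kernel of
\[
U_0(q)\to\Delta_q:=M^{\mathrm{ab}}(\FF_q)\otimes\ZZ/l^n\cong(\ZZ/l^n)^2.
\]
By \cite[\S\S6--7]{BK}, the double cosets of the positive elements of $M$ span a commutative subalgebra of the Hecke algebra of $U_1(q)$, which contains $\Delta_q$. Moreover $\Pi_q^{U_1(q)}$ is equivariantly the space of invariants of $M\cap U_1(q)$ in the Jacquet module.

On a constituent of the Jacquet module, one or two of these double cosets give, up to powers of $q$, the characteristic polynomial of Frobenius on the first block of its parameter. Let $e_q$ be the projector onto the part where this polynomial reduces to that of $\rb(\phi_q)$ on $V_A$. It is defined on every finitely generated $\cO$-module on which these operators act. The following lemma is a variant of results in \cite{Th,Wh}.

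\begin{lemma}\label{local}
Let $\Pi\in\cA$. If $e_q\Pi_q^{U_1(q)}\neq0$, then this space is a line and $\rho_\Pi$ is allowed at $q$. The group $\Delta_q$ acts on the line by the character that corresponds to $\rho_\Pi:I_q\to Z$ under class field theory. Furthermore, $e_q\Pi_q^{U_0(q)}\neq0$ if and only if $\Pi_q$ is unramified.
\end{lemma}
\begin{proof}
Assume that $\Pi_q^{U_1(q)}\neq0$. The semisimplified parameter is then a sum of characters. Since $q\equiv1\bmod l$, the monodromy operator preserves the reductions of the Frobenius eigenvalues. So the parameter factors through $\widehat M$. Being tempered, $\Pi_q$ is a summand of the induction of the tempered representation $\Pi_M$ with this parameter.

By the geometric lemma, $\Pi_M$ occurs once in the Jacquet module of the induction. The first block of any other constituent has a Frobenius eigenvalue whose reduction is not in $A$. So $e_q\Pi_q^{U_1(q)}$ is either zero or the space of invariants of $\Pi_M$. The latter is nonzero only if $\Pi_M$ is a twist of an unramified principal series, and then it is a line. If $\Pi_q$ is unramified, the induction is irreducible. All the claims follow.
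\end{proof}

Let $U^p_{0,n}$ and $U^p_{1,n}$ be obtained from $U^p$ by imposing these levels at $Q_n$, and put $\Delta_n=\prod_q\Delta_q$ and $e_n=\prod_q e_q$. Choose a neat open normal subgroup $U'$ of $U^p$ inside $\ker\tau$, which differs from $U^p$ only at $S$. Put $\Xi=U^p/U'$, and fix a stable lattice in $\tau$.

At level $U^p_{0,n}$, each finite isotropy group in $G(\QQ)$ or $G'(\QQ)$ embeds in $\Xi$. Since $l^{2n}$ divides $q-1$, it has trivial image in $\Delta_n$ once $l^n\geq|\Xi|$. We consider only such $n$.

\begin{lemma}\label{old}
If $\Pi\in\cA$ is unramified at $p$, then $e_n\Hom_{U^p_{1,n}}(\tau,\Pi^p)=0$.
\end{lemma}
\begin{proof}
Take hyperspecial level at $p$. By the remark on isotropy groups, the complex Siegel threefolds of levels $U^p_{1,n}$ and $U^p_{0,n}$ form a topological covering with group $\Delta_n$. The sheaf attached to $\VV\otimes\tau^\vee$ upstairs is the pullback of a constructible sheaf with free stalks. Its cohomology complex is therefore perfect over the local ring $\cO[\Delta_n]$. So is the direct summand cut out by $\fm$ and $e_n$.

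By Theorem \ref{gal}(2), this summand has rational cohomology only in degree $3$. Taking Euler characteristics shows that this cohomology is free over $E[\Delta_n]$. Its $\Delta_n$-invariants vanish, by Lemma \ref{local} and our standing assumption. So it is zero.
\end{proof}

\subsection{The Hecke algebras}
Apply \S\ref{s:van} with the neat level $U'\cap U^p_{1,n}$. Let $W_n$ be the module \eqref{W}, and $\fa_n\subset\TT_n$ its annihilator. Apply the functor $e_n\Hom_\Xi(\tau,-)$ to $L$ and to $\Phi_\fm$. By Lemma \ref{old} and Theorems \ref{gal} and \ref{JL}, the same representations $\Pi$ occur in the two resulting lattices, and all of them are of type IIa at $p$. By comparing ranks, $\can$ is surjective after inverting $l$.

The operator $\beta$ of Theorem \ref{gal}(3) preserves both lattices. On the first it is $p$ times the Atkin--Lehner operator, and on the second it is $p^{-1}\Frob_p$. Let $L_n$ and $\Phi_n$ be the summands on which $\beta$ has the same reduction as it has for $\pi$. Let $T_n\subset\End(\Phi_n)$ be generated by $\TT_n$ and $\beta$. It is local, reduced and $\cO$-flat, and it also acts on $L_n$.

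By Carayol's lemma, the $\rho_\Pi$ come from a representation over $T_n$, which is isomorphic to the twist of its dual by the similitude. The resulting perfect pairing is alternating, since this holds for each $\Pi$. By Lemma \ref{local} we obtain a map $R_n(Q)\to T_n$. Its image contains the images of $\TT_n$ and of $\Delta_n$.

\begin{lemma}\label{free}
The module $\Phi_n$ is free over $\cO[\Delta_n]$, of a rank $d>0$ that is independent of $n$. For $v\in S$, the similitude of $\rho_\Pi|_{G_{\QQ_v}}$ takes only finitely many values as $n$ varies and $\Pi$ runs through the representations in $\Phi_n$.
\end{lemma}
\begin{proof}
Freeness follows from the remark on isotropy groups. The rank is the dimension of $(\Phi_n\otimes E)^{\Delta_n}$. It is independent of $n$ by Lemma \ref{local} and Theorem \ref{JL}, and $\pi$ contributes to it.

Up to finitely many fixed characters, the central character of $\Pi$ is a Dirichlet character of order dividing $l^n$ and of conductor dividing $\prod_{q\in Q_n}q$. Such a character is trivial on $\QQ_v^\times$, because $v$ is an $l^n$th power modulo each $q$.
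\end{proof}

In particular $\beta$ takes values in a finite set that does not depend on $Q$ or $n$. We may assume from the start that this set lies in $\cO$.

\subsection{Mazur's principle}
In $M_4(T_n)$ put
\[
\sF=\rho_n(\Frob_p),\qquad\sN=\rho_n(\sigma_p)-1,\qquad\sC=\text{the adjugate of }\sF-\beta.
\]
Let $\fn\subset T_n$ be the ideal generated by the entries of $\sN$. By Theorem \ref{JL}, $\delta$ acts on $\Phi_n$ as the element $c_0+c_1p\beta^{-1}\tr\sF$ of $T_n$.

\begin{proposition}\label{mazur}
Let $t\in\fa_n$ and $g=|\Xi|\,t\delta$. Then $(g^3\sC_{ij})^d\in\fn$ for all $i,j$.
\end{proposition}
\begin{proof}
Averaging Corollary \ref{comp} over $\Xi$ gives $g\Phi_n\subset\can(L_n)$, and $gy\in\Phi_n$ whenever $y\in\Phi_n\otimes E$ has $\var(y)\in L_n$. Since $\sN=\var\circ\can$, it follows that
\[
g^2\bigl(L_n\cap\sN(L_n\otimes E)\bigr)\subset\sN L_n.
\]
The algebra $T_n[G_\QQ]$ acts on $L_n$ through its quotient $M_4(T_n)$. For each $\Pi$, the image of $\sC$ is the $\beta$-eigenline, which is the image of $\sN$. Thus $g^2\sC L_n\subset\sN L_n$.

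Multiplying by matrix units on both sides gives $g^2\sC_{ij}L_n\subset\fn L_n$. Applying $\can$ gives $g^3\sC_{ij}\Phi_n\subset\fn\Phi_n$. Finally, $\Phi_n$ is a faithful $T_n$-module with $d$ generators, so the claim follows from the Cayley--Hamilton theorem.
\end{proof}

\section{Main level lowering theorem}
\begin{proof}[Proof of Theorem \ref{main}]
We keep the assumption of \S\ref{s:mazur} and derive a contradiction.

\emph{Step 1: patching.} By Lemma \ref{free}, the limit $\Phi_\infty$ is free of rank $d$ over the limit $S_\infty=\cO[[y_1,\dots,y_{2|Q|}]]$ of the rings $\cO[\Delta_n]$. Let $\mathbf T$ be the image of $T_\infty$ in $\End_{S_\infty}(\Phi_\infty)$. It is finite and torsion free over $S_\infty$, so it is equidimensional of dimension $2|Q|+1$. It is also finite over $R(Q)$.

We keep the notations $\sF,\sN,\sC,\beta,\delta,\fn$ over $\mathbf T$. Since $\rb$ is unramified at $p$, the ideal $\fn$ is proper. Let $\eta$ be a prime minimal over $\fn$, and let $r$ be the corank of $\sF-\beta$ at $\eta$. Then $1\leq r\leq4$.

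\emph{Step 2: $\eta$ has height at most $r$.} Let $J$ be the matrix of the symplectic form. Each $\rho_\Pi(\sigma_p)$ is a transvection along the $\beta$-eigenline. So over $\mathbf T$ the matrix $\sN J^{-1}$ is symmetric, its $2\times2$ minors vanish, and $(\sF-\beta)\sN=0$. At a geometric point we can therefore write $\sN J^{-1}=xx^t$, with $x\in\ker(\sF-\beta)$.

Near $\eta$, some $r$ of the four coordinates determine the vectors of this kernel. So the vanishing locus of $\sN$ near $\eta$ is, as a set, that of $r$ diagonal entries of $\sN J^{-1}$. The claim follows from Krull's theorem.

Let $Y$ be the image in $\Spec R(Q)$ of the closure of $\eta$. Then $\dim Y\geq2|Q|+1-r$, and Theorem \ref{estimate} applies to $Y$.

\emph{Step 3: the places other than $p$.} For $v\in S\cup\{\infty\}$ with $v\neq p$, consider the liftings at $v$ that are conjugate to some $\rho_\Pi|_{G_{\QQ_v}}$, with $\Pi$ in some $\Phi_n$. Let $A_v$ be the reduced $\cO$-flat quotient of the lifting ring defined by their Zariski closure.

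For finite $v$ these liftings have finitely many similitudes, by Lemma \ref{free}. They have finitely many inertial types, because the level at $v$ is fixed. At $l$ they have a fixed regular Hodge type. By the dimension formula of \cite{BG}, $A_v$ has relative dimension at most $\dim\Sp_4=10$ for $v\neq l$, and at most $10+4$ for $v=l$. For $v=\infty$ the bound is $6$, the largest dimension of a conjugacy class of involutions in $G$. These bounds add up to $10|S|$.

The map $R^{\mathrm{loc}}\to\cO(Y^\square)$ factors through all the $A_v$. Let $A_p$ be the image in $\cO(Y^\square)$ of the lifting ring at $p$. Theorem \ref{estimate}(2) gives
\begin{equation}\label{lower}
\dim A_p\geq11-r.
\end{equation}

\emph{Step 4: the place $p$.} On the closure of $\eta$, the function $\beta$ is the image of a constant in $\cO^\times$. The lifting over the domain $A_p$ is unramified. So $A_p$ is a quotient of a completed local ring of the $\cO$-scheme
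\[
\cD_r=\{f\in G:\ \nu(f)=p\beta^2,\ \mathrm{corank}(f-\beta)\geq r\}.
\]
Over a field, consider the variety of pairs $(f,x)$ with $\nu(f)=p\beta^2$, $x\in\PP^3$ and $fx=\beta x$. It is irreducible of dimension $9$, since the stabilizer of a nonzero vector in $\Sp_4$ is connected of dimension $6$. Its fibers over $\cD_r$ have dimension at least $r-1$. So both fibers of $\cD_r$ over $\cO$ have dimension at most $10-r$.

In characteristic zero, $\cD_1$ is irreducible and contains the elements $\mathrm{diag}(a,\beta,p\beta,p\beta^2/a)$. Hence its generic element has corank $1$, and the trace is not constant on it. For $r\geq2$ it follows that the generic fiber of $\cD_r$ has dimension at most $9-r$.

If $\eta$ had characteristic $l$, or if $r\geq2$, we would get $\dim A_p\leq10-r$. This contradicts \eqref{lower}. So $\eta$ has characteristic zero and $r=1$. By \eqref{lower} again, $\Spec A_p$ dominates the generic fiber of $\cD_1$. Therefore $\sC$, $\delta$ and $|\Xi|$ are all nonzero at $\eta$.

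\emph{Step 5: the contradiction.} Let $\theta$ be the homomorphism from $\prod_n\TT_n$ to the residue field of $\eta$. Passing to the limit in Proposition \ref{mazur} and using Step 4, we find that $\theta(\prod_n\fa_n)=0$.

On the other hand, $\Gamma/\Gamma'$ is abelian and the similitude is trivial on $\Gamma'$. By Theorem \ref{estimate}(1), $\rho_\eta(\Gamma')$ is therefore Zariski dense in $\Sp_4$. Given $\gamma\in\Gamma'$, the Chebotarev theorem provides Frobenius elements at good primes $v_n$ which agree with $\gamma_n$ on $W_n$, and on $\rho_n$ modulo the $n$th power of the maximal ideal. Then $\theta((P_{v_n})_n)$ is the characteristic polynomial of $\rho_\eta(\gamma)$. Proposition \ref{tors} gives $\theta(\prod_n\fa_n)\neq0$. This contradiction proves the theorem.
\end{proof}

\end{document}
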